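\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}

\title{Minimum $k$-way cut of bounded size in single-exponential\\ and near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of splitting a graph into $k$ components by removing as few edges as possible, when at most $s$ edges may be removed. Kawarabayashi and Thorup [2011] solved it in $s^{s^{O(s)}}n^2$ time. Later work brought the dependence on the parameters down to $s^{O(s)}$ and then to $s^{O(k)}$, but a bound of $2^{O(s)}$ has remained open, even with an arbitrary polynomial in $n$.

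We give a deterministic algorithm with running time
\[O(m)+(1+s/k)^{O(k)}\,n\log^3 n.\]
For every $k$ this is at most $O(m)+2^{O(s)}n\log^3n$. The latter bound also holds for finding a lightest $k$-way cut with at most $s$ edges in a weighted graph. In unweighted graphs of bounded average degree we find a minimum $k$-way cut in $2^{O(k)}n\log^3 n$ time. One ingredient is that a $\lambda$-edge-connected graph has only $(2\lambda)^{O(b/\lambda)}$ important cuts of size at most $b$ between two given vertices.
\end{abstract}

\section{Introduction}
A {\em $k$-way cut} of a graph is a set of edges whose removal leaves at least $k$ components. Given $k$ and a size bound $s$, we want a minimum $k$-way cut, or a report that all $k$-way cuts have more than $s$ edges. Graphs are undirected and may have parallel edges. We write $n$ and $m$ for the numbers of vertices and edges.

Kawarabayashi and Thorup \cite{KT11} showed that the problem is fixed-parameter tractable (FPT) in $s$, with a running time that is doubly exponential in $s$ and quadratic in $n$. Our main result, Theorem~\ref{thm:main}, is a deterministic algorithm with running time
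\begin{equation}\label{eq:main}
O(m)+(1+s/k)^{O(k)}\,n\log^3 n .
\end{equation}
Since $(1+s/k)^k\le e^s$, this is single-exponential in $s$ and near-linear in $n$. The parameter factor is also at most $s^{O(k)}$, which was the best previous dependence (see Table~\ref{tab}). When $s=O(k)$, it is $2^{O(k)}$, while all the earlier bounds are $k^{\Omega(k)}$.

\begin{table}[ht]
\begin{center}
\begin{tabular}{l|ll}
 & running time & \\\hline
Kawarabayashi and Thorup \cite{KT11} & $s^{s^{O(s)}}n^2$ &\\
Chitnis et al.~\cite{CCHPP16} & $s^{O(s^2)}n^{O(1)}$ &\\
Cygan et al.~\cite{CKL21} & $s^{O(s)}n^{O(1)}$ &\\
Lokshtanov et al.~\cite{LSS20} & $s^{O(k)}n^{O(1)}$ &\\
Anand et al.~\cite{ALLLS25} & $(s/\varepsilon)^{O(s/\varepsilon)}m^{1+\varepsilon}$ & randomized\\
Li and Vaughn \cite{LV26} & $O(m)+k^{O(k)}s^{6k-6}\,n(\log n)^{O(k)}$ & randomized\\
This paper & $O(m)+(1+s/k)^{O(k)}\,n\log^3n$ &
\end{tabular}
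\caption{Algorithms for a minimum $k$-way cut of size at most $s$.}\label{tab}
\end{center}
\end{table}

Single-exponential algorithms were recently found for minimum bisection, by Kumabe \cite{Kum26} and by Anand, Kipouridis and W\c{e}grzycki \cite{AKW26}. Kumabe asks if the same can be done for $k$-way cut, and points out the obstacle. A dynamic program must record how the cut partitions a boundary of $O(s)$ vertices. With two sides there are $2^{O(s)}$ partitions, but with $k$ sides there are $k^{O(s)}$. We answer the question by showing that only $2^{O(s)}$ of these partitions can occur in a given graph, and that they can be combined efficiently.

\subsection{More history}
\paragraph{General graphs.}
Without a size bound the problem is NP-hard, and polynomial for each fixed $k$, as shown by Goldschmidt and Hochbaum \cite{GH94}. The exponent of $n$ was reduced to about $2k$ by random contractions \cite{KS96} and by tree packing \cite{Tho08}, and later to about $k$ \cite{GHLL22,Vau26}. For simple graphs it is now about $6k/7$ \cite{LV26}. Downey et al.~\cite{DEFPR03} proved W[1]-hardness in $k$, so we cannot expect a constant in place of the exponent $O(k)$ in (\ref{eq:main}).

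The recent FPT algorithms use the unbreakable tree decompositions introduced by Cygan et al.~\cite{CLPPS19}. Decompositions with parameters $O(s)$ can be built in $s^{O(s^2)}n+O(m)$ time \cite{Kor25}, in randomized $s^{O(s)}m\log^{O(1)}n$ time \cite{ALLS27}, and, for edge cuts, in $2^{O(s)}n^{O(1)}$ time \cite{Kum26,AKW26}. With polylogarithmic losses in the parameters, randomized $\tilde O(m+sn)$ time suffices \cite{LV26}. None of these is enough for (\ref{eq:main}), so we build our own decomposition. Unlike Korhonen \cite{Kor25}, we pay logarithmic factors in $n$. Also, we have not optimized the constant in our exponent, and we do not improve the explicit exponent $6k-6$ of \cite{LV26}.

\paragraph{Sparse graphs.}
If the average degree is bounded, then the minimum $k$-way cut has $O(k)$ edges, so the earlier general algorithms give a factor $k^{O(k)}$. We get $2^{O(k)}n\log^3n$ time. This covers simple planar and bounded genus graphs, for which \cite{KT11} gave a separate $2^{O(k^2)}n$ time algorithm.

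\paragraph{Techniques.}
We first add $O(s)$ edges of weight zero to make the graph $\lambda$-edge-connected, where $\lambda$ is about $s/k$. The aim is then to make only one guess for every $\lambda$ cut edges, each guess having $\lambda^{O(1)}$ outcomes on average.

We achieve this for Marx's important cuts \cite{Mar06}, where the general bound is $4^b$ for cuts of size at most $b$ \cite{CLL09}. The proof combines an encoding along flow paths with a relative version of a theorem of Beideman, Chandrasekaran and Wang \cite{BCW23}, which says that an approximate minimum cut is determined by a few vertices.

In \cite{Kum26,AKW26}, important cuts toward an artificial sink are used to list the ways in which one connected set can meet a terminal set. We apply this idea to all the components of a $k$-way cut in turn, each paying only for its own boundary. As in \cite{Kar00,Tho08,LSS20}, we also use a spanning tree that crosses a cut few times. Finally, we count components by color coding \cite{AYZ95} one designated vertex in each. This lets us take unions of partial solutions without checking how they overlap.

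Our decomposition is an edge version of an unbreakable decomposition of logarithmic depth, cf.~\cite{ILSS23,ALLLS25}. It uses uncrossing against a potential, in the spirit of \cite{CKL21}, and local searches for important cuts, an idea also used in \cite{ALLS27}. We prove everything that we need about it.

\section{Single-exponential algorithm to find minimum $k$-way cuts of bounded size}
This section proves the following.

\begin{theorem}\label{thm:main}
Given an unweighted graph $G$ and positive integers $k$ and $s$, we can deterministically find a minimum $k$-way cut, or report that there is none with at most $s$ edges, in $O(m)+(1+s/k)^{O(k)}n\log^3n$ time.
\end{theorem}

\subsection{The highly connected problem}\label{sec:reduction}
We will derive Theorem~\ref{thm:main} from a weighted statement. Here connectivity and size count edges and ignore the weights. Weights are only added and compared, at unit cost.

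\begin{theorem}\label{thm:conn}
Let $H$ be a $\lambda$-edge-connected graph with $m$ edges and non-negative edge weights $w$, and let $s\ge\lambda\ge1$. In $(2\lambda)^{O(s/\lambda)}m\log^3m$ time we can deterministically find a lightest $k$-way cut among those with at most $s$ edges, or report that there is none.
\end{theorem}

Both the derivation and the proof of Theorem~\ref{thm:conn} use Gabow's connectivity algorithm.

\begin{lemma}[Gabow \cite{Gab95}, see also \cite{Kar00}]\label{lem:gabow}
Given a connected graph with $m$ edges and an integer $\lambda$, in $O(\lambda m\log m)$ time we can find either a bipartition of the vertices crossed by fewer than $\lambda$ edges, or $\lambda$ spanning trees such that each edge is in at most two of them.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:conn}]
If $G$ has $c$ components, we pick a vertex from each, identify these vertices, and decrease $k$ by $c-1$. This gives an equivalent instance, and $(1+s/k)^k$ does not increase. So we may assume that $G$ is connected and that $2\le k\le s+1$.

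Using \cite{NI92}, we find in linear time $s$ edge-disjoint forests, each maximal among the edges not in the previous ones. The ends of any other edge are joined by $s+1$ edge-disjoint paths, so we may contract all the other edges. This leaves at most $sn$ edges. If fewer than $k$ vertices remain, there is no solution.

We try $s'=k-1,\dots,s$ in increasing order, looking for a $k$-way cut with at most $s'$ edges. Put $\lambda=\lfloor s'/(k-1)\rfloor+1$ and start with $H=G$. In round $i=1,\dots,k-1$, we apply Lemma~\ref{lem:gabow} to $H$. If $H$ is $\lambda$-edge-connected, we stop. Otherwise we get a set $A_i$ with fewer than $\lambda$ edges leaving it. We then pick $u_i\in A_i$ and $v_i\notin A_i$, and add $\lambda$ parallel edges $u_iv_i$ to $H$.

Suppose all $k-1$ rounds are completed. The edges of $G$ leaving the sets $A_i$ form a set $F$ of size at most $(k-1)(\lambda-1)\le s'$. The pair $u_i,v_i$ is separated by $A_i$ but by no later set. Hence the indicator vectors of $A_1,\dots,A_{k-1},V(G)$ are linearly independent. They are all constant on each component of $G-F$, so $F$ is a $k$-way cut.

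Otherwise $H$ is $\lambda$-edge-connected, and we have added at most $(k-1)\lambda\le2s'$ edges. Give these weight $0$, and give the edges of $G$ weight $1$. Then $G$ has a $k$-way cut with at most $s'$ edges if and only if $H$ has one with at most $3s'$ edges and weight at most $s'$. We decide this by Theorem~\ref{thm:conn}.

For the time bound, note that $3s'/\lambda<3k$, that $2\lambda\le4(1+s/k)$, and that $1+s/k\ge3/2$. Polynomial factors in $s$ are absorbed because $s\le(1+s/k)^k$.
\end{proof}

From now on we fix $H$, $w$, $\lambda$, $s$ and $k\ge2$ as in Theorem~\ref{thm:conn}, along with $\lambda$ spanning trees of $H$ from Lemma~\ref{lem:gabow}. We write $O^*$ for $O$ with factors $(2\lambda)^{O(s/\lambda)}$ suppressed. In particular $s=O^*(1)$. Every component of a solution is left by at least $\lambda$ edges, so we may assume $k\le 2s/\lambda$, and then $2^k=O^*(1)$.

A set with $N$ elements has at most $\lambda^r(1+1/\lambda)^N\le\lambda^re^{N/\lambda}$ subsets of size at most $r$. A sequence of positive integers is determined by its set of partial sums. This gives

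\begin{observation}\label{obs:count}
Let $b\ge\lambda$. There are $(2\lambda)^{O(b/\lambda)}$ ways to choose $O(b/\lambda)$ out of $O(b)$ elements, and $(2\lambda)^{O(b/\lambda)}$ sequences of $O(b/\lambda)$ positive integers with sum $O(b)$.
\end{observation}

\begin{lemma}\label{lem:tree}
Given $b\ge\lambda$ and a set $T$ of at most $b$ vertices, in $(2\lambda)^{O(b/\lambda)}$ time we can produce a list that contains $P\cap T$ for every $P\subseteq V(H)$ that is left by at most $b$ edges of $H$.
\end{lemma}
\begin{proof}
One of our $\lambda$ trees has at most $2b/\lambda$ edges leaving $P$. A walk around this tree uses each edge twice, so membership in $P$ changes at most $4b/\lambda$ times along its preorder. The same holds for the subsequence formed by $T$. We try each tree, each status of the first vertex of $T$, and each set of positions for the changes. Observation~\ref{obs:count} bounds the number of choices.
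\end{proof}

\paragraph{Pieces and terminals.}
We call a non-empty vertex set $X$ {\em connected} if $H[X]$ is connected. We write $E(X)$ for the set of edges of $H[X]$, which we say are {\em spanned} by $X$, and we put $m_X=|E(X)|$.

\begin{definition}
A {\em piece} is a connected set $X$ together with at least $\lambda$ {\em sink edges}, which join vertices of $X$ to an extra vertex $z$. Each vertex of $X$ must have at least as many sink edges as it has edges in $H$ leaving $X$. The vertices of $X$ with sink edges form the set $T_X$ of {\em terminals}.
\end{definition}

For $P\subseteq X$, let $\delta(P)$ be the set of edges of the piece that leave $P$, sink edges included, and let $d(P)=d_X(P)=|\delta(P)|$. Thus $d(X)$ is the number of sink edges. Note that $d(P)$ bounds both the number of terminals in $P$ and the number of edges of $H$ leaving $P$. Moreover,
\begin{equation}\label{eq:lambda}
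d(P)\ge\lambda\quad\text{for all non-empty }P\subseteq X.
\end{equation}
A connected set $Y\subseteq X$ {\em induces} a piece, obtained by identifying $X\setminus Y$ with $z$. This does not change $d$ on subsets of $Y$.

\subsection{Closed sets}
Fix a piece $X$. A non-empty set $R\subseteq X$ is {\em closed} if $d(R')>d(R)$ whenever $R\subsetneq R'\subseteq X$. The connected closed sets containing a vertex $v$ are the sides of the important cuts between $v$ and $z$.

For non-empty $S\subseteq X$, consider the sets $R$ with $S\subseteq R\subseteq X$ that minimize $d(R)$. By submodularity, there is a unique largest one. We call it the {\em closure} $\cl(S)$. It is closed. If $Q\supseteq S$ is closed, then
\[d(Q\cup\cl(S))\le d(Q)+d(\cl(S))-d(Q\cap\cl(S))\le d(Q),\]
so $\cl(S)\subseteq Q$. Thus $\cl(S)$ is the smallest closed superset of $S$. If $S$ is connected, then so is $\cl(S)$, for dropping a component that misses $S$ would decrease $d$.

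The next lemma says that a closed set has few generators. For $g=0$ it is essentially the theorem of \cite{BCW23}. We need a version that does not pay for boundary edges that are already present.

\begin{lemma}\label{lem:gen}
Let $R$ be closed, and let $Q=\cl(R\cup S_1\cup\dots\cup S_j)$, where omitting any one $S_i$ gives a smaller closure. Put $g=|\delta(R)\cap\delta(Q)|$. Then $j\lambda\le2(d(Q)-g)$.
\end{lemma}
\begin{proof}
We may assume $j\ge1$. Put $Q_0=Q$, and for $i\ge1$, let $Q_i$ be the closure with $S_i$ omitted. Then $R\subseteq Q_i\subseteq Q$ and $d(Q_i)\le d(Q)$. For $x\in X\cup\{z\}$, let $M(x)=\{i\in\{0,\dots,j\}:x\notin Q_i\}$. For $1\le i,t\le j$, define
\[P_i=\{x:M(x)=\{i\}\},\qquad L_t=\{x:|M(x)|\le t\}.\]
The set $P_i$ contains $S_i\setminus Q_i\ne\emptyset$, so $d(P_i)\ge\lambda$. The set $L_t$ contains $R$ and all the $S_i$, so $d(L_t)\ge d(Q)$. Hence it suffices to prove
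\[\sum_{i=1}^jd(P_i)+2g+\sum_{t=2}^jd(L_t)\le\sum_{i=0}^jd(Q_i).\]

Consider an edge $xy$, with $p=|M(x)|\le q=|M(y)|$. It contributes $|M(x)\triangle M(y)|\ge q-p$ to the right side. If $p=q$, it contributes to the left side only if its ends are in two different sets $P_i$, and then it contributes $2$ to each side.

Suppose $p<q$. The interval $I=\{p,\dots,q-1\}$ has $q-p$ elements, and the edge is counted in $d(L_t)$ exactly when $t\in I$. It remains to charge the first two terms to $I\cap\{0,1\}$. If the edge is counted in $g$, then $p=0$ and $q=j+1$, so $I$ contains both $0$ and $1$, and neither end is in any $P_i$. Otherwise, at most one end is in some $P_i$, and if this happens, then $I$ contains $0$ or $1$.
\end{proof}

A {\em flow call} on $S$ with bound $b$ either reports that $d(\cl(S))>b$, or returns $\cl(S)$ and $d(\cl(S))$ edge-disjoint paths from $S$ to $z$, each with only its first vertex in $S$. It takes at most $b+1$ searches for an augmenting path.

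\begin{lemma}\label{lem:closed}
For $v\in X$ and $b\ge\lambda$, there are $(2\lambda)^{O(b/\lambda)}$ connected closed sets $W$ with $v\in W$ and $d(W)\le b$. They can be listed in the time of $(2\lambda)^{O(b/\lambda)}$ flow calls with bound $b$.
\end{lemma}
\begin{proof}
A {\em code} is a sequence of $b$ non-negative integers with sum at most $b$ and with at most $4b/\lambda$ non-zero entries. By Observation~\ref{obs:count}, there are $(2\lambda)^{O(b/\lambda)}$ codes. We describe a deterministic decoder, and then show that each $W$ is the output for some code.

The decoder builds connected closed sets $R_0\subseteq R_1\subseteq\cdots$ and edge sets $Z_t\subseteq\delta(R_t)$. It starts with $R_0=\cl(\{v\})$ and $Z_0=\emptyset$. Write $d_t=d(R_t)$ and $d_{-1}=0$. Round $t$ goes as follows.
\begin{enumerate}
\item Find $d_t$ edge-disjoint paths from $R_t$ to $z$. Each edge of $\delta(R_t)$ is the first edge of exactly one path. A path is {\em active} if its first edge is not in $Z_t$. If no path is active, output $R_t$ and stop.
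\item Set $R=R_t$. For each active path, read the next entry $a$ of the code, and {\em push} $a$ times along the path. A push replaces $R$ by $\cl(R\cup\{u\})$, where $u$ is the first vertex of the path outside $R$.
\item Let $R_{t+1}$ be the resulting set. Let $Z_{t+1}$ contain, from each of the $d_t$ paths, its first edge leaving $R_{t+1}$.
\end{enumerate}
We abort if a push has $u=z$, or if a closure has $d>b$. Since $|Z_t|=d_{t-1}$, round $t$ has $d_t-d_{t-1}$ active paths. So we read at most $b$ entries in total, and make $O(b)$ flow calls.

Now fix $W$. We choose the entries so as to maintain $R_t\subseteq W$ and $Z_t\subseteq\delta(W)$. This holds for $t=0$ because $W$ is closed. In round $t$, let $S_i$ be the vertex set of the longest initial segment of the $i$th active path that stays in $W$. We aim for
\[R_{t+1}=\cl\Big(R_t\cup\bigcup_iS_i\Big)\subseteq W.\]
Choose a minimal subfamily of the $S_i$ that gives the same closure together with $R_t$, and let $j_t$ be its size. On each chosen path we push until $R\supseteq S_i$. Each such push uses a vertex $u\in S_i$. On the other paths we use the entry $0$. This produces the desired $R_{t+1}$.

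Every path first leaves $R_{t+1}$ where it first leaves $W$. For an active path this holds because $S_i\subseteq R_{t+1}\subseteq W$, and an inactive path leaves $W$ by its first edge. Thus $Z_{t+1}\subseteq\delta(W)$. When the decoder stops, we have $\delta(R_t)=Z_t\subseteq\delta(W)$, and since $W$ is connected, $R_t=W$.

It remains to check that the entries, padded with zeros, form a code. Every push increases $d(R)$, and $d(R)\le d(W)$ for closed $R\subseteq W$, so the sum is at most $b$. From $R_t\subseteq R_{t+1}\subseteq W$ we get $Z_t\subseteq\delta(R_t)\cap\delta(R_{t+1})$. Lemma~\ref{lem:gen} therefore gives $j_t\lambda\le2(d_{t+1}-d_{t-1})$. This telescopes to $\sum_tj_t\le4b/\lambda$.
\end{proof}

\begin{lemma}\label{lem:trace}
Suppose $d(X)=O(s)$, $v\in T_X$ and $\lambda\le b=O(s)$. In $O^*(m_X+1)$ time we can produce a list $L(X,v,b)$ of $(2\lambda)^{O(b/\lambda)}$ sets that contains $P\cap T_X$ for every connected $P\subseteq X$ with $v\in P$ and $d(P)\le b$.
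\end{lemma}
\begin{proof}
The set $W=\cl(P)$ is among those listed by Lemma~\ref{lem:closed}, and it has at most $b$ terminals. For each listed $W$, apply Lemma~\ref{lem:tree} to $W\cap T_X$.
\end{proof}

If $X$ is a single vertex $v$, then $L(X,v,b)$ just consists of $\{v\}$, however large $d(X)$ is.

\subsection{A hierarchy of pieces}
If a piece $X$ is partitioned into a family $\Y$ of pieces, we define the {\em load} of $W\subseteq X$ as
\[\|W\|=\sum_{Y\in\Y}d_Y(W\cap Y).\]
When the pieces are induced by $X$, we have $d_Y=d$. In that case the definition makes sense for any partition, and
\begin{equation}\label{eq:load}
\|W\|=d(W)+2\cdot\#\{\text{edges of $E(W)$ between different classes}\}.
\end{equation}
We want a partition in which every connected set with a small boundary has a small load. To find it fast, we need flow calls that only look at a small part of the graph.

\paragraph{Regions.}
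For an integer $1\le\nu\le m_X$, we can partition $E(X)$ in linear time into connected subgraphs, called {\em regions}, each with between $\nu$ and $3\nu$ edges (see Appendix~\ref{app:regions}). Pick any vertex of each region as its {\em center}. Let $X^\nu$ be the piece obtained from $X$ by adding, for each region, a sink edge at its center. We write $d^\nu$ for the function $d$ of this piece.

\begin{lemma}\label{lem:regions}
Let $P\subseteq X$.
\begin{itemize}
\item[(i)] $P$ spans at most $3\nu\, d^\nu(P)$ edges.
\item[(ii)] If $P$ spans fewer than $\nu$ edges, then $d^\nu(P)\le2d(P)$.
\item[(iii)] If $d(X)=O(s)$, then a flow call on $S$ in $X^\nu$ with bound $O(s)$ takes $s^{O(1)}(\nu+|S|)$ time.
\end{itemize}
\end{lemma}
\begin{proof}
A region that meets $P$ either has an edge leaving $P$ or has its center in $P$. So at most $d^\nu(P)$ regions meet $P$, which gives (i). In (ii), every region with its center in $P$ has an edge leaving $P$, so $P$ gets at most $d(P)$ new sink edges. Part (iii) is proved in Appendix~\ref{app:regions}.
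\end{proof}

\paragraph{Covering the sets with small boundary.}
In the next two lemmas, $X$ is a piece with at least two vertices and with $18s<d(X)=O(s)$.

\begin{lemma}\label{lem:cover}
In $O^*(m_X\log^2m)$ time we can find a family $\W$ of connected subsets of $X$ such that
\begin{itemize}
\item[(i)] each member has $d\le6s$, and no member contains another;
\item[(ii)] each vertex is in $O^*(\log m)$ members;
\item[(iii)] each connected $P\subseteq X$ with $|P|\ge2$ and $d(P)\le3s$ is contained in a member.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\nu$ range over $m_X$ and the powers of two below $m_X$. Put $\mu=\lfloor\nu/(36s)\rfloor$. As {\em start vertices} for $\nu$ we use the centers of $X^\mu$, or all vertices if $\mu=0$. There are $O(sm_X/\nu)$ of them. From each start vertex we run Lemma~\ref{lem:closed} in $X^\nu$ with $b=6s$. By Lemma~\ref{lem:regions}(i), the sets in these runs have $O(s\nu)$ vertices, so by Lemma~\ref{lem:regions}(iii), a run takes $O^*(\nu)$ time. This is $O^*(m_X)$ for each $\nu$.

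All the sets found have $d\le d^\nu\le6s$. We remove duplicates by sorting. By the count in Lemma~\ref{lem:closed}, a vertex is then in $O^*(1)$ sets for each $\nu$, which gives (ii).

For (iii), note that $P\ne X$ because $d(X)>3s$. Hence $1\le m_P<m_X$, and some $\nu$ satisfies $\nu/2\le m_P<\nu$. The set $P$ contains a start vertex for $\nu$. Otherwise $\mu\ge1$ and $d^\mu(P)=d(P)\le3s$, and Lemma~\ref{lem:regions}(i) would give $m_P\le9s\mu\le\nu/4$. By Lemma~\ref{lem:regions}(ii) we have $d^\nu(P)\le6s$. So the closure of $P$ in $X^\nu$ is found.

Finally, we keep only the maximal sets. To recognize them, we compute the sizes of all non-empty pairwise intersections, looking at $O^*(\log^2m)$ pairs for each vertex.
\end{proof}

\paragraph{Uncrossing the cover.}
Next we turn the overlapping sets into a partition.

\begin{lemma}\label{lem:partition}
In $O^*(m_X\log^2m)$ time we can partition $X$ into connected sets, each a single vertex or with $d\le18s$, so that $\|P\|\le21s$ for every connected $P\subseteq X$ with $d(P)\le3s$.
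\end{lemma}
\begin{proof}
Take $\W$ from Lemma~\ref{lem:cover}. Consider the edges of $E(X)$ that are spanned by some member and leave no member. We call the components of the graph on $X$ with these edges {\em atoms}. Every member is a union of atoms, and every atom with more than one vertex lies in a member. We start with the partition into atoms. We maintain that each class is either an atom, or a union of atoms with $d\le6s$. Our potential is $\Phi=\sum_Yd(Y)$, summed over the classes. Initially $\Phi\le2m_X+d(X)$.

Suppose some $W\in\W$ has $\|W\|>18s$. For a class $Y$ meeting $W$, let $\beta_Y$ be the number of edges from $Y\cap W$ to $Y\setminus W$, and let $\alpha_Y=d(Y\cap W)-\beta_Y$. Then
\[\sum_Y(\alpha_Y+\beta_Y)=\|W\|,\qquad\sum_Y\beta_Y\le d(W)\le6s.\]
Let $W'$ be the union of the sets $Y\cap W$ with $\alpha_Y\ge\beta_Y$. We remove the vertices of $W'$ from their classes, and make $W'$ a new class.

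A class $Y$ that loses vertices becomes $Y\setminus W$, and $d(Y\setminus W)=d(Y)-\alpha_Y+\beta_Y\le d(Y)$. If $Y$ is an atom, it disappears. The set $W'$ is obtained from $W$ by dropping the sets $Y\cap W$ with $\alpha_Y<\beta_Y$. Each drop removes at least $\beta_Y$ boundary edges and creates at most $\alpha_Y$, so $d(W')\le6s$. Thus the invariant is kept. The change in $\Phi$ is
\[d(W')-\sum_{Y:\,\alpha_Y\ge\beta_Y}(\alpha_Y-\beta_Y)\le6s-\sum_Y(\alpha_Y-\beta_Y)\le18s-\|W\|<0.\]

So after $O^*(m_X)$ steps, all members have load at most $18s$. A class that is an atom with several vertices lies in a member, and hence has $d\le18s$. A set $P$ as in the lemma is either a single vertex, with $\|P\|=d(P)$, or it lies in a member $W$. In the latter case (\ref{eq:load}) gives $\|P\|\le d(P)+\|W\|\le21s$. At the end we split each class into its components. This changes no load, and no component has a larger $d$ than its class.

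For the running time, fix a member $W$. Another member that meets $W$ is connected and not contained in $W$, so it spans one of the at most $6s$ edges of $\delta(W)$. Hence only $O^*(\log m)$ members meet $W$. An edge of $E(W)$ between different atoms leaves one of these members. So if we contract the atoms at the outset, each member has only $O^*(\log m)$ vertices and incident edges. In that time we can compute its load, or perform a step on it. A step relabels only vertices of $W$, so we only recompute the loads of the members meeting $W$. Keeping a list of the overloaded members, we spend $O^*(\log^2m)$ time per step.
\end{proof}

\paragraph{Building the hierarchy.}
We now build a rooted tree of pieces. The root is $V(H)$ with $\lambda$ sink edges, all at one vertex $v_0$. The leaves are the pieces with a single vertex. Adapting a term from \cite{KT11}, a {\em good separation} of a piece $X$ is a partition into two sets $A$ and $B$ with at most $s$ edges between them, such that each has at least $2s$ sink edges. The children of a non-leaf $X$ are given by the first rule below that applies.
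\begin{enumerate}
\item If $m_X<108s$, the children are the single vertices of $X$.
\item If $d(X)\le18s$, the only child is $X^\nu$, where $\nu=\lfloor m_X/(108s)\rfloor$.
\item If $X$ has a good separation $A,B$, the children are the components of $H[A]$ and of $H[B]$.
\item Otherwise, the children are the sets from Lemma~\ref{lem:partition}.
\end{enumerate}
In rules 1, 3 and 4 the children are induced pieces. Rule 2 adds at most $m_X/\nu\le216s$ sink edges. In rule 3 each child has $d\le d(X)-2s+s$. It follows that
\begin{equation}\label{eq:deg}
d(X)\le234s\quad\text{for every non-leaf }X.
\end{equation}
From now on, loads in $X$ are taken with respect to its children, unless we say otherwise.

\begin{lemma}\label{lem:hierarchy}
The hierarchy has depth $O(\log m)$ and can be built in $O^*(m\log^3m)$ time. Each non-leaf $X$ satisfies one of the following.
\begin{itemize}
\item[(i)] $\|X\|\le450s$.
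\item[(ii)] For every $F\subseteq E(X)$ with $|F|\le s$, there is a component $K$ of $H[X]-F$ that contains a terminal of $X$, such that every component $W$ of $H[X\setminus K]$ has $\|W\|\le21s$.
\end{itemize}
\end{lemma}
\begin{proof}
Follow a path down from the root. Rule 3 decreases $d$ by at least $s$, and rule 4 gives a leaf or a piece with $d\le18s$. So we reach a leaf or apply rule 2 within every $O(1)$ levels. Suppose rule 2 is applied to $X$, and next to $Y$. Then $Y$ is induced by $X^\nu$ and $d^\nu(Y)\le18s$. Lemma~\ref{lem:regions}(i) gives $m_Y\le54s\nu\le m_X/2$. This bounds the depth.

A side $A$ of a good separation has $d(A)\le235s$, so Lemma~\ref{lem:tree} gives $O^*(1)$ candidates for $A\cap T_X$. For each candidate with at least $2s$ sink edges on both sides, we use at most $s+1$ augmentations to test if $s$ edges separate it from the other terminals in $H[X]$. Thus every rule takes $O^*(m_X\log^2m)$ time. The pieces on one level are disjoint, so the time bound follows.

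Rules 1--3 give (i), by (\ref{eq:load}) and (\ref{eq:deg}). Under rule 4, we have $d(X)>18s$ and no good separation. If all components of $H[X]-F$ had fewer than $2s$ sink edges, then some union of them would have between $2s$ and $4s$, and this would be a side of a good separation. So some component $K$ has at least $2s$ sink edges, and then $X\setminus K$ has fewer than $2s$. Each component $W$ of $H[X\setminus K]$ therefore has $d(W)\le3s$, and (ii) follows from Lemma~\ref{lem:partition}.
\end{proof}

\subsection{Few partitions of the terminals}
Let $X$ be a non-leaf. In this subsection $\Y$ is either the family of children of $X$ or just $\{X\}$, and loads are with respect to $\Y$. Put $U=\bigcup_{Y\in\Y}T_Y$. A {\em link} is an edge of $E(X)$ between different members of $\Y$. Both ends of a link are in $U$. We assume that the lists $L(Y,v,b)$ have been computed for all $\lambda\le b\le452s$.

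\begin{definition}
Let $P_1,\dots,P_r$ be disjoint connected subsets of $X$ whose union is connected, and suppose $\sum_i\|P_i\|\le452s$. The family of the non-empty sets $P_i\cap U$ is called a {\em pattern}.
\end{definition}

\begin{lemma}\label{lem:patterns}
For $v\in U$, in $O^*(1)$ time we can list families of disjoint subsets of $U$, including all the patterns that cover $v$. Each listed family covers $O(s)$ vertices, which are incident to $O(s)$ links.
\end{lemma}
\begin{proof}
We first treat a single set. For $u\in U$ and $\lambda\le b\le452s$, we claim that we can produce a list $L^+(u,b)$ of $(2\lambda)^{O(b/\lambda)}$ sets that contains $P\cap U$ for every connected $P$ with $u\in P$ and $\|P\|\le b$.

Call the components of the graphs $H[P\cap Y]$, $Y\in\Y$, the {\em chunks} of $P$. A chunk $Q\subseteq Y$ has {\em cost} $d_Y(Q)$. The costs add up to $\|P\|$, and each is at least $\lambda$ by (\ref{eq:lambda}). So there are at most $b/\lambda$ chunks. We explore them starting from the chunk that contains $u$. When we enter a chunk, we append to a queue all the links incident to its terminals, in a fixed order. Their number is at most the cost of the chunk, so the queue gets at most $b$ entries in total. We scan the queue, and when a link leads to a chunk not yet seen, we mark this position of the queue and enter the chunk. Since $P$ is connected, we enter every chunk, and we do so at a terminal.

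We can replay this exploration, and recover $P\cap U$, from the following data:
\begin{itemize}
\item the marked positions;
\item the costs $b_1,b_2,\dots$ of the chunks, in the order they are entered;
\item for the $i$th chunk $Q\subseteq Y$, entered at $u_i$, the index of $Q\cap T_Y$ in $L(Y,u_i,b_i)$.
\end{itemize}
The first two items have $(2\lambda)^{O(b/\lambda)}$ possible values by Observation~\ref{obs:count}. The last has $\prod_i(2\lambda)^{O(b_i/\lambda)}=(2\lambda)^{O(b/\lambda)}$. We replay all the choices, aborting a replay if the queue grows beyond $b$ entries or the data make no sense. This proves the claim.

Now consider a pattern that covers $v$, and put $W=\bigcup_iP_i$. Since $\|W\|\le\sum_i\|P_i\|$, we can guess $W\cap U$ from $L^+(v,452s)$. We then repeatedly take the first vertex $u$ of $W\cap U$ that is not yet assigned to a set. We guess the load of the set $P_i$ that contains $u$, and guess $P_i\cap U$ from $L^+(u,\|P_i\|)$. The guessed loads are at least $\lambda$ each and add up to $O(s)$. So there are $O^*(1)$ sequences of loads, and for each of them there are $\prod_i(2\lambda)^{O(\|P_i\|/\lambda)}=O^*(1)$ choices of sets. We discard a family if its sets overlap, or if it has more than $452s$ vertices or incident links. No pattern is discarded.
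\end{proof}

\subsection{Colored powercuts}
Kawarabayashi and Thorup \cite{KT11} work with a {\em powercut}, which stores a best cut for each partition of the terminals and each number of components. We use a variant where the number of components is replaced by a set of colors.

Order the vertices of $H$ by the smallest depth at which they are terminals in the hierarchy, breaking ties arbitrarily. The first vertex of a set is its {\em leader}. A terminal of a piece remains a terminal in the child that contains it. So if $U$ is the set of terminals of the children of $X$, then
\begin{equation}\label{eq:order}
T_X\subseteq U,\quad\text{and the vertices of $U$ precede those of $X\setminus U$.}
\end{equation}
Fix a coloring of $V(H)$ with $k-1$ colors.

A {\em cut of $X$} is any set $F\subseteq E(X)$ with $|F|\le s$. The components of $H[X]-F$ induce a partition $\pi_X(F)$ of $T_X$. A component without terminals is {\em hidden}, and $C_X(F)$ is the set of colors of the leaders of the hidden components. The {\em signature} of $F$ is $(\pi_X(F),C_X(F),|F|)$. A cut $F'$ {\em dominates} $F$ if
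\[\pi_X(F')\text{ refines }\pi_X(F),\qquad C_X(F')\supseteq C_X(F),\qquad|F'|\le|F|,\qquad w(F')\le w(F).\]

\begin{definition}
A {\em colored powercut} of $X$ is a family of cuts with distinct signatures such that every cut of $X$ is dominated by one of them.
\end{definition}

To {\em prune} a family of cuts, we keep one lightest cut for each signature that occurs. Every discarded cut is dominated by a kept one. The following is our bound on the number of states.

\begin{lemma}\label{lem:states}
The cuts of a piece $X$ in the hierarchy have only $O^*(1)$ distinct signatures.
\end{lemma}
\begin{proof}
This is trivial for a leaf. Otherwise the components $P_i$ of $H[X]-F$ satisfy $\sum_id(P_i)\le d(X)+2s\le236s$. Hence $\pi_X(F)$ is a pattern for $\Y=\{X\}$, and it covers every terminal. By Lemma~\ref{lem:patterns} there are $O^*(1)$ such patterns. The rest of the signature has at most $2^{k-1}(s+1)$ values.
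\end{proof}

For a leaf, $\{\emptyset\}$ is a colored powercut. Now let $X$ be a non-leaf, and suppose we have colored powercuts of its children. Below, $U$, links and patterns refer to the children. For a child $Y$ we write $C_Y(F)$ for $C_Y(F\cap E(Y))$.

\begin{lemma}\label{lem:subst}
Let $F$ and $F'$ be cuts of $X$ that contain the same links. Suppose that
\begin{itemize}
\item[(i)] any two terminals of a child $Y$ that are connected in $H[Y]-F'$ are connected in $H[X]-F$, and
\item[(ii)] $\bigcup_YC_Y(F')\supseteq\bigcup_YC_Y(F)$, where $Y$ ranges over the children.
\end{itemize}
Then $\pi_X(F')$ refines $\pi_X(F)$, and $C_X(F')\supseteq C_X(F)$.
\end{lemma}
\begin{proof}
A path in $H[X]-F'$ between two vertices of $U$ consists of links outside $F$ and of paths between terminals inside children. By (i), its ends are connected in $H[X]-F$. This proves the refinement.

The components of $H[X]-F$ that miss $U$ are exactly the hidden components of the children, and likewise for $F'$. So the colors of their leaders are kept, by (ii). Any other hidden component $K$ of $H[X]-F$ has its leader $u$ in $U$, by (\ref{eq:order}). Let $K'$ be the component of $u$ in $H[X]-F'$. We have just shown that $K'\cap U\subseteq K\cap U$. By (\ref{eq:order}), $K'$ is hidden and its leader is $u$.
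\end{proof}

\paragraph{Local cuts.}
A cut $F$ is {\em tight} if each of its edges joins two different components of $H[X]-F$. Every cut is dominated by a tight subset with the same components. A tight cut is {\em local} if there is a connected set $W$ with $\|W\|\le450s$ such that $X\setminus W$ is empty or a single component of $H[X]-F$.

\begin{lemma}\label{lem:local}
In $O^*(|X|)$ time we can produce a family of cuts of $X$ that dominates every local cut.
\end{lemma}
\begin{proof}
We include all the cuts from the colored powercuts of the children. In addition, for each $v\in U$, we process each family listed by Lemma~\ref{lem:patterns} as follows.

Extend the family to a partition of $U$ by putting the uncovered vertices in one extra class. Let $I$ be the set of links between different classes. A child is {\em touched} if it has a covered vertex. For a touched child $Y$, a cut $F_Y$ from its colored powercut is {\em compatible} if no component of $H[Y]-F_Y$ has terminals from two classes. For each color set $C$ and each $j\le s-|I|$, we choose one compatible cut $F_Y$ for every touched child, so that
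\[\bigcup_YC_Y(F_Y)=C,\qquad\sum_Y|F_Y|=j,\]
and the total weight is minimum. If there is such a choice, we include $I\cup\bigcup_YF_Y$. To find these choices, we go through the $O(s)$ touched children one at a time, keeping a lightest partial choice for each pair $(C,j)$. This takes $O^*(1)$ time per family.

Let $F$ be a local cut with set $W$. Every edge of $F$ has an end in $W$, since $F$ is tight. Suppose first that $W$ misses $U$. Then $W$ and all its incident edges are in one child $Y$, so $F\subseteq E(Y)$. Some cut that we included dominates $F$ in $Y$, and by Lemma~\ref{lem:subst} it also dominates $F$ in $X$.

Suppose now that $W$ meets $U$. The components $P_i$ of $H[X]-F$ inside $W$ satisfy $\sum_i\|P_i\|\le\|W\|+2s\le452s$. So they give a pattern, which we process. Its extension is exactly the partition of $U$ by the components of $H[X]-F$, and so $I$ is the set of links in $F$. A child that meets $W$ is touched, since either it contains $W$, or $W$ spans a link with an end in it. Hence the untouched children span no edge of $F$.

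For each touched child $Y$, take a cut from its colored powercut that dominates $F\cap E(Y)$. This cut is compatible. Let $C$ be the union of the color sets of these cuts, and let $j$ be their total size. The cut $F'$ that we include for $(C,j)$ has $|F'|\le|F|$ and $w(F')\le w(F)$, and it has the same links as $F$. Condition (i) of Lemma~\ref{lem:subst} holds for the touched children by compatibility, and for the others because they are connected in $H[X]-F$. Condition (ii) holds by the choice of $C$. Thus $F'$ dominates $F$.
\end{proof}

\paragraph{Unions of local cuts.}
Let $\A_1$ be obtained by pruning the family from Lemma~\ref{lem:local} together with the empty cut. For $i\ge1$, let $\A_{i+1}$ be obtained by pruning
\[\{A\cup B:\ A\in\A_i,\ B\in\A_1,\ |A\cup B|\le s\}.\]
Since $\emptyset\in\A_1$, the family $\A_{i+1}$ dominates every cut that $\A_i$ dominates.

\begin{lemma}\label{lem:union}
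$\A_s$ is a colored powercut of $X$.
\end{lemma}
\begin{proof}
It suffices to dominate each non-empty tight cut $F$. In case (i) of Lemma~\ref{lem:hierarchy}, $F$ is local with $W=X$, and we are done. In case (ii), take the component $K$, and let $W_1,\dots,W_r$ be the components of $H[X\setminus K]$. Let $F_i$ consist of the edges of $F$ with an end in $W_i$. These sets partition $F$. Since $X$ is connected, each $W_i$ has an edge to $K$. This edge is in $F_i$, so $r\le s$.

For $J\subseteq\{1,\dots,r\}$, consider $H[X]-\bigcup_{i\in J}F_i$. Its components are those of $H[X]-F$ inside the sets $W_i$ with $i\in J$, plus the single component $K\cup\bigcup_{i\notin J}W_i$. The last one is not hidden. So each $F_i$ is local. Moreover, writing $F_{\le i}=F_1\cup\dots\cup F_i$, we see that $\pi_X(F_{\le i+1})$ is the coarsest common refinement of $\pi_X(F_{\le i})$ and $\pi_X(F_{i+1})$, and that
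\[C_X(F_{\le i+1})=C_X(F_{\le i})\cup C_X(F_{i+1}).\]

We show by induction that $\A_i$ dominates $F_{\le i}$. For $i=1$ this is Lemma~\ref{lem:local}. Let $A\in\A_i$ dominate $F_{\le i}$, and let $B\in\A_1$ dominate $F_{i+1}$. Adding edges to a cut can only refine $\pi_X$. It also cannot remove a color from $C_X$: when a hidden component is split, its leader leads one of the parts, and this part is hidden. Hence $\pi_X(A\cup B)$ refines $\pi_X(F_{\le i+1})$, and $C_X(A\cup B)\supseteq C_X(F_{\le i+1})$. Since $F_{\le i}$ and $F_{i+1}$ are disjoint and the weights are non-negative, the size and weight of $A\cup B$ are at most those of $F_{\le i+1}$. So $A\cup B$ dominates $F_{\le i+1}$.
\end{proof}

\subsection{Analysis and implementation}
We can now finish the proof of Theorem~\ref{thm:conn}. We build the hierarchy in $O^*(m\log^3m)$ time, and the lists of Lemma~\ref{lem:trace} in $O^*(m)$ time per level.

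Naor, Schulman and Srinivasan \cite{NSS95} construct, in $2^{O(k)}n\log n$ time, a family of $2^{O(k)}\log n$ colorings with $k-1$ colors such that any $k-1$ vertices get distinct colors in one of them. For each of these colorings we compute colored powercuts bottom-up. Among all the cuts stored at the root whose color set has all $k-1$ colors, we return a lightest one. If there is none, we report that there is no solution.

A returned cut has at most $s$ edges. It leaves at least $k-1$ hidden components besides the component of $v_0$, so it is a $k$-way cut. Conversely, an optimal cut $F$ leaves at least $k-1$ components that miss $v_0$. Some coloring gives distinct colors to the leaders of $k-1$ of them. For this coloring, the root stores a cut that dominates $F$. This cut has all the colors and weight at most $w(F)$.

For the running time, fix a coloring and a non-leaf $X$. Lemma~\ref{lem:local} produces $O^*(|X|)$ cuts. By Lemma~\ref{lem:states}, the families $\A_i$ have size $O^*(1)$, so they lead to only $O^*(1)$ further cuts. To prune, we need the signature of each cut. Appendix~\ref{app:sign} shows how to compute it in $O^*(\log m)$ time after $O(m_X\log m)$ preprocessing. Thus we spend $O^*(m_X\log m)$ time on $X$. Summing over $O(\log m)$ levels and $O^*(\log m)$ colorings gives $O^*(m\log^3m)$. This proves Theorem~\ref{thm:conn}, and hence Theorem~\ref{thm:main}.

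\section{Weighted graphs and sparse graphs}
The identification of components and the sparsification in Section~\ref{sec:reduction} preserve all tight cuts with at most $s$ edges. They are therefore valid with non-negative weights as well. Applying Theorem~\ref{thm:conn} with $\lambda=1$ to the resulting graph, we get

\begin{theorem}
In a graph with non-negative edge weights, we can deterministically find a lightest $k$-way cut among those with at most $s$ edges, if there is one, in $O(m)+2^{O(s)}n\log^3n$ time.
\end{theorem}

In an unweighted graph, the density provides a size bound. If $k\le n$, the $k-1$ vertices of smallest degree have total degree at most $2m(k-1)/n$, and their incident edges form a $k$-way cut. So we can use Theorem~\ref{thm:main} with $s/k\le2m/n$.

\begin{theorem}
A minimum $k$-way cut of an unweighted graph with $n\ge k$ vertices can be found deterministically in $(1+m/n)^{O(k)}n\log^3n$ time. For graphs of bounded average degree, the time is $2^{O(k)}n\log^3n$.
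\end{theorem}

\appendix
\section{Regions and local flows}\label{app:regions}
\paragraph{Finding the regions.}
This is a standard tree partition. Take a rooted spanning tree of $H[X]$, and treat each non-tree edge as a pendant edge at one of its ends. Working bottom-up, each vertex $u$ passes to its parent a leftover subtree that contains $u$ and has fewer than $\nu$ edges. At $u$ we collect the leftovers of its children one at a time, each with the edge to that child. Each adds at most $\nu$ edges. As soon as the collection has at least $\nu$ edges, we make it a region and start a new collection. These regions have fewer than $2\nu$ edges. Since $m_X\ge\nu$, there is at least one region, and we merge the leftover at the root into a region with which it shares a vertex.

\paragraph{Proof of Lemma~\ref{lem:regions}(iii).}
Each vertex has a list of the regions that contain it. During a flow call on $S$ with bound $b$, some regions are {\em opened}; initially none is. The {\em work graph} consists of $S$, the sink edges of $X$, and the opened regions with their added sink edges. A vertex is {\em free} if it lies in an unopened region. The flow stays in the work graph. So in the residual graph of $X^\nu$, every free vertex can reach $z$ through an unopened region and its center.

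We repeatedly search from $S$ in the residual work graph. If we reach $z$, we augment. Otherwise, if we reach a free vertex, possibly in $S$, we open an unopened region that contains it, and then the next search reaches $z$. We stop if the flow exceeds $b$, or if we reach neither $z$ nor a free vertex. A vertex that is not free has all its edges in the work graph, so in the latter case the flow is maximum in $X^\nu$.

At most $b+1$ regions are opened, so the work graph has size $O(s\nu+|S|)$. We can test if a vertex is free, and find an unopened region containing it, by reading at most $b+2$ entries of its list.

We get the paths by decomposing the flow. The closure $\cl(S)$ is the largest source side of a minimum cut, so it consists of the vertices that cannot reach $z$ in the residual graph of $X^\nu$. These are the vertices of the work graph that are not free, and that can reach neither $z$ nor a free vertex in the residual work graph. One backward search finds them. The total time is $s^{O(1)}(\nu+|S|)$. \qed

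\section{Computing signatures}\label{app:sign}
We use the standard reduction from connectivity under edge failures to range searching. Number the vertices of a non-leaf $X$ in the preorder of a spanning tree of $H[X]$. View each edge of $E(X)$ as a point whose coordinates are the numbers of its ends. After $O(m_X\log m)$ preprocessing, we can count the points in a rectangle in $O(\log m)$ time \cite{Cha88}. With a balanced binary tree over the numbers, we can also find the leader of an interval in $O(\log m)$ time.

Let $F$ be a cut of $X$. The subtree below each tree edge in $F$ is an interval. The ends of these intervals split the numbers into at most $2s+1$ elementary intervals. All vertices of an elementary interval have the same edges of $F$ on their tree path to the root, so they lie in one component of $H[X]-F$. For each pair of elementary intervals, we count the edges between them and subtract those in $F$. This tells us which intervals are adjacent in $H[X]-F$, and hence gives each component as a union of intervals. We then locate the $O(s)$ terminals, and find the leader of each hidden component. Altogether we get the signature in $s^{O(1)}\log m$ time.

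\end{document}
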